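\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\Aff{{\mathbb A}}
\def\Qb{\overline{\mathbb Q}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\td}{td}
\let\epsilon\varepsilon

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}

\begin{document}
\title{Counting Exceptional Approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Suppose that $\alpha$ is a real algebraic number of degree $d\ge 2$ and that $\rho=2+\delta>2$. By Roth's theorem \cite{Ro}, the inequality
\begin{equation}\label{eqRoth}
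|\alpha-\beta|\le H(\beta)^{-\rho}
\end{equation}
has only finitely many solutions $\beta\in\QQ$. Here $H$ is the absolute height. A solution is called {\it large} if $H(\beta)\ge H(\alpha)$. The number of large solutions is bounded in terms of $d$ and $\rho$ alone. For fixed $\rho$, the best published bound is due to Evertse, and has had the order $\log d\,\log\log d$ since the 1990s. We show that the true order is $\log d$.

The counting problem and its history are described in Section \ref{SecCount}. The main result there is Theorem \ref{TheoremA}. It bounds the number of large solutions by $200\,\delta^{-3}\log(2d)$ when $\delta\le1$, and shows that the greatest possible number has the order $\log d/\log\rho$, uniformly for $3\le\rho\le d$. The proof rests on Theorem \ref{TheoremRL}, a form of Roth's lemma in which the required ratio of successive degrees does not depend on the number of variables.

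Section \ref{SecApp} contains two applications. The first is a quantitative Subspace Theorem over $\QQ$ in which the number of subspaces is logarithmic in the degree of the coefficients (Theorem \ref{TheoremS}). The second concerns the continued fraction of an algebraic number (Corollary \ref{CorCF}).

In Section \ref{SecEx} we construct examples. They show that the dependence on the degree in Theorems \ref{TheoremA} and \ref{TheoremS} is optimal, and that the ratio in Theorem \ref{TheoremRL} is optimal up to a factor of $2$. We do not know the optimal dependence on $\delta$ as $\delta\to0$. The upper bounds are proved in Sections \ref{SecRL}, \ref{SecK} and \ref{SecS}.

\section{The number of solutions in Roth's theorem}\label{SecCount}

\subsection{Heights}
For a place $v$ of a number field $K$, let $\|\cdot\|_v$ be the associated absolute value which restricts to a standard absolute value on $\QQ$. We fix an extension of it to $\Qb$, and put $n_v=[K_v:\QQ_v]/[K:\QQ]$. Thus $\sum_v n_v\log\|x\|_v=0$ for $x\in K^*$, and $\sum_{v\mid\infty}n_v=1$. For a nonzero vector $x$ over $K$, let $\|x\|_v$ be the maximum norm, and let
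$$
h(x)=\sum_vn_v\log\|x\|_v,\qquad H(x)=e^{h(x)}.
$$
This defines the height of a point of projective space. A number $\beta$ is identified with $(\beta:1)\in\PP^1$, so $H(p/q)=\max(|p|,|q|)$ for a reduced fraction. The norms and the height of a polynomial are those of its vector of coefficients.

\subsection{Rational approximations}
Let $N(d,\rho)$ be the maximum of the number of large solutions of (\ref{eqRoth}), taken over all real algebraic $\alpha$ of degree $d$.

\begin{Question}\label{Q1} How fast does $N(d,\rho)$ grow with $d$?
\end{Question}

The first estimate for the number of solutions of (\ref{eqRoth}) is that of Davenport and Roth \cite{DR}, which is exponential in $d^2$. Bombieri and van der Poorten \cite{BP} reduced the dependence on $d$ to a power of $\log d$, and Schmidt \cite{S3} gave bounds for $3\le\rho\le d$ which improve as $\rho$ grows. Evertse \cite{E2} reached the order $\log d\,\log\log d$. In the form of Theorem 1.1 of \cite{E3}, his bound for the number of large solutions with $H(\beta)\ge2$ is
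\begin{equation}\label{eqEv}
2^{25}\delta^{-3}\log(2d)\log\left(\delta^{-1}\log(2d)\right)\qquad(0<\delta\le1).
\end{equation}
The solutions which are not large behave differently. Their number can be of order $\log\log H(\alpha)$, by Mueller and Schmidt \cite{MS}.

The following theorem answers Question \ref{Q1}.

\begin{Theorem}\label{TheoremA} Suppose that $d\ge2$ and $\rho=2+\delta>2$.
\begin{enumerate}
\item[1)] If $\delta\le1$, then $N(d,\rho)\le 200\,\delta^{-3}\log(2d)$.
\item[2)] If $\rho\ge3$, then $N(d,\rho)\le 220\,\dfrac{\log(2d)}{\log\rho}+31$.
\item[3)] For every $\rho>2$, $N(d,\rho)\ge\left\lceil\dfrac{\log d}{\log(\rho-1)}\right\rceil-1$.
\end{enumerate}
In particular, $N(d,\rho)$ has the order $\log d$ as $d\to\infty$ with $\rho$ fixed. For $3\le\rho\le d$, it lies between two positive absolute constants times $\log d/\log\rho$.
\end{Theorem}

Statement 1) removes the whole of the last factor of (\ref{eqEv}), so it also improves the dependence on $\delta$.

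Like (\ref{eqEv}), the theorem counts the solutions without bounding their heights. An effective form of Roth's theorem was announced in 2026; see the report in \cite{W} on work of Alp\"oge and of H{\o}ystad. As reported there, it bounds the logarithmic height of a solution by a multiplier $M(d,\delta)$ times the logarithmic size of the minimal polynomial of $\alpha$. The gap principle turns such a bound into a count of order $\delta^{-1}\log(dM)$, which would match 1) only if $M\le d^{O(\delta^{-2})}$. We have not seen the value of $M$, and we make no use of that work.

\subsection{Number fields}
The upper bounds hold for any number field and any number of places. For points $x=(x_0:x_1)$ and $y=(y_0:y_1)$ of $\PP^1(\Qb)$, let
$$
\Delta_v(x,y)=\frac{\|x_0y_1-x_1y_0\|_v}{\|(x_0,x_1)\|_v\,\|(y_0,y_1)\|_v}.
$$

\begin{Theorem}\label{TheoremK} Suppose that $K$ is a number field and that $\mathcal A\subset\PP^1(\Qb)$ is a set of at most $d$ points, stable under ${\rm Gal}(\Qb/K)$, with $h(\alpha)\le h_0$ for all $\alpha\in\mathcal A$. Let $S$ be a finite set of places of $K$. For $v\in S$, let $\alpha_v\in\mathcal A$ and $c_v\ge0$, where $\sum_{v\in S}c_v=\rho=2+\delta>2$. Then the number of $\beta\in\PP^1(K)$ such that
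\begin{equation}\label{eqSys}
\Delta_v(\alpha_v,\beta)^{n_v}\le H(\beta)^{-c_v}\quad\mbox{for all }v\in S
\end{equation}
and $H(\beta)\ge\max(e^{h_0},4^{1/\delta})$ is at most
$$
182\,\delta^{-3}\log(2d)\ \mbox{ if }\delta\le1,\qquad 220\,\frac{\log(2d)}{\log\rho}+15\ \mbox{ if }\rho\ge3.
$$
\end{Theorem}

This is proved in Section \ref{SecK}.

\begin{proof}[Proof of Theorem \ref{TheoremA}] Apply Theorem \ref{TheoremK} with $K=\QQ$, $S=\{\infty\}$ and $\mathcal A$ the set of conjugates of $\alpha$. Since $\Delta_\infty(\alpha,\beta)\le|\alpha-\beta|$, only the solutions $p/q$ with $1\le q<4^{1/\delta}$ remain to be counted. Those with $2^k\le q<2^{k+1}$ lie in an interval of length $2\cdot4^{-k}$ and are more than $4^{-k-1}$ apart, so there are at most $8$ of them. This adds at most $8\lceil 2/\delta\rceil$ solutions. That number is at most $18\delta^{-3}\log(2d)$ if $\delta\le 1$, and at most $16$ if $\delta\ge1$. We obtain 1) and 2). Statement 3) follows from Theorem \ref{TheoremEx} below.
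\end{proof}

\subsection{Roth's lemma}
Let $r=(r_1,\ldots,r_m)$ be a vector of positive integers. For $k\in\NN^m$, put
$$
|k|_r=\sum_{i=1}^m\frac{k_i}{r_i},\qquad \partial_k=\prod_{i=1}^m\frac1{k_i!}\frac{\partial^{k_i}}{\partial x_i^{k_i}}.
$$
The index of a nonzero polynomial $P(x_1,\ldots,x_m)$ at a point $\beta$ is
$$
\ind_\beta P=\min\{|k|_r\mid\partial_kP(\beta)\ne0\}.
$$

\begin{Theorem}\label{TheoremRL} Suppose that $0<\epsilon\le1$ and that
\begin{equation}\label{eqRatio}
r_i/r_{i+1}>1/\epsilon\quad\mbox{for }1\le i<m.
\end{equation}
Let $P\in\Qb[x_1,\ldots,x_m]$ be nonzero, of degree at most $r_i$ in $x_i$. Suppose that $\beta=(\beta_1,\ldots,\beta_m)\in\Qb^m$ satisfies
\begin{equation}\label{eqHt}
r_ih(\beta_i)>\epsilon^{-m}\left(h(P)+4(r_1+\cdots+r_m)\right)\quad\mbox{for }1\le i\le m.
\end{equation}
Then $\ind_\beta P<\epsilon m$.
\end{Theorem}

In Roth's original lemma, the ratios are doubly exponential in $m$. Evertse \cite{E1} used the method of Faltings' product theorem \cite{Fa} to prove the version on which (\ref{eqEv}) depends. Apart from the normalization of heights, it has $2m^2/\epsilon$ in place of $1/\epsilon$ in (\ref{eqRatio}), and $(3m^2/\epsilon)^m$ in place of $\epsilon^{-m}$ in (\ref{eqHt}). In applications $m$ is of order $\log d$, and each of these two conditions costs a factor $\log m$. Thus both have to be improved.

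Our proof, in Section \ref{SecRL}, also follows the method of \cite{Fa} and \cite{E1}. The gain of one ratio $r_i/r_{i+1}$ for each unit of codimension is an idea from \cite{E1}. Sharper multiplicity estimates were brought into the subject by Philippon \cite{Ph}, and by R\'emond \cite{Re}, who also improved on the usual search for a common component. Our choice of a subvariety and our estimate for its multiplicity serve the same purposes. The results of \cite{Re} concern the general product theorem, where the required ratio is exponential in the dimension.

\section{Applications}\label{SecApp}

Theorem \ref{TheoremRL} also determines the dependence on the degree in Schmidt's Subspace Theorem. For $x\in\ZZ^n$, let $\|x\|$ be the maximum norm.

\begin{Theorem}\label{TheoremS} Suppose that $n\ge2$ and $0<\delta\le1$. Let $L_1,\ldots,L_n$ be linearly independent linear forms in $n$ variables, whose coefficients are real algebraic numbers of degree at most $D$ and height at most $H$. Let $c_1,\ldots,c_n\le1$ be real numbers with $c_1+\cdots+c_n\le-\delta$. Then the solutions $x\in\ZZ^n$ of
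\begin{equation}\label{eqSub}
|L_i(x)|\le|\det(L_1,\ldots,L_n)|^{1/n}\,\|x\|^{c_i}\quad\mbox{for }1\le i\le n
\end{equation}
with $\|x\|\ge\max(H,n^{2n/\delta})$ lie in a union of at most
$$
C(n,\delta)\log(2D)
$$
proper subspaces of $\QQ^n$, where $C(n,\delta)$ depends only on $n$ and $\delta$.
\end{Theorem}

The first quantitative Subspace Theorem is due to Schmidt \cite{S2}. The bounds of Evertse \cite{E2}, of Evertse and Schlickewei \cite{ES} and of Evertse and Ferretti \cite{EF} all have the order $\log D\,\log\log D$ in $D$. For the system (\ref{eqSub}), see Theorem 2.1 of \cite{E3}. Those results apply over number fields and are explicit in $n$ and $\delta$. We improve only the dependence on $D$. The proof of Theorem \ref{TheoremS} occupies Section \ref{SecS}.

Our second application uses the dependence on $\delta$ in Theorem \ref{TheoremA}. Let $p_n/q_n$ be the convergents of a real algebraic irrational number. Davenport and Roth \cite{DR} proved that $\log\log q_n=O(n/\sqrt{\log n})$. Adamczewski and Bugeaud \cite{AB} lowered the bound to $n^{2/3+o(1)}$. The same kind of argument now gives the following.

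\begin{Corollary}\label{CorCF} Suppose that $\alpha$ is a real algebraic number of degree $d\ge2$. Then
$$
\log\log q_n\le9\,(\log 2d)^{1/3}\,n^{2/3}+O_\alpha(1).
$$
\end{Corollary}

\begin{proof} We may assume that $0<\alpha<1$, so that $H(p_k/q_k)=q_k$. Choose $k_0$ with $q_{k_0}\ge\max(H(\alpha),2)$, and write $q_{k+1}=q_k^{1+\delta_k}$ for $k\ge k_0$. Then $|\alpha-p_k/q_k|<q_k^{-2-\delta_k}$. Let $A=200\log(2d)$. For $0<\delta\le1$, at most $A\delta^{-3}$ indices $k\ge k_0$ have $\delta_k\ge\delta$. In particular, only finitely many $\delta_k$ exceed $1$. Thus, up to a bounded term, $\log\log q_n$ is at most
$$
\sum_{k_0\le k<n}\min(\delta_k,1)\le\int_0^\infty\min(n,A\delta^{-3})\,d\delta=\frac32A^{1/3}n^{2/3}.\qedhere
$$
\end{proof}

\section{Lower bounds}\label{SecEx}

The next construction is in the spirit of the examples of Mueller and Schmidt \cite{MS}.

\begin{Theorem}\label{TheoremEx} Suppose that $\rho>2$, and that $d\ge2$ and $\nu\ge1$ are integers with $(\rho-1)^\nu<d$. Then for every sufficiently large integer $B$, there is a real algebraic number $\alpha$ of degree $d$ with $H(\alpha)\le B$, such that (\ref{eqRoth}) has $\nu$ distinct solutions in $(0,1)$ of height at least $B$.
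\end{Theorem}

\begin{proof} We define a continued fraction $[0;a_1,\ldots,a_\nu]$ with convergents $p_k/q_k$. Let $a_1=B$, so that $p_1=1$ and $q_1=B$. Given that $p_k$ is odd, choose an integer $a_{k+1}$ between $2q_k^{\rho-2}$ and $2q_k^{\rho-2}+2$ so that $p_{k+1}=a_{k+1}p_k+p_{k-1}$ is odd. Then $q_{k+1}\ge2q_k^{\rho-1}$, and $\log q_k\sim(\rho-1)^{k-1}\log B$ as $B\to\infty$. Hence for large $B$,
\begin{equation}\label{eqB}
q_\nu^{\rho-1}\le(B/2)^d\quad\mbox{and}\quad 5q_\nu\le B^d.
\end{equation}
Let $\xi=p_\nu/q_\nu$. We have $0<\xi\le1/B$, and $|\xi-p_k/q_k|\le\frac12q_k^{-\rho}$ for $1\le k\le\nu$.

The polynomial $g(X)=X^d-2(q_\nu X-p_\nu)$ is Eisenstein at $2$. Put $\eta=(2/B)^d/(2q_\nu)$. Then $g(\xi)>0$, and $g(\xi+\eta)\le0$ since $\xi+\eta\le2/B$. So $g$ has a real root $\alpha$ with $|\alpha-\xi|\le\eta$. By (\ref{eqB}), $\eta\le\frac12q_\nu^{-\rho}$, so every $p_k/q_k$ with $1\le k\le \nu$ satisfies (\ref{eqRoth}). Finally, $H(\alpha)^d$ is the Mahler measure of $g$, which is at most $1+2q_\nu+2p_\nu\le B^d$.
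\end{proof}

\begin{Corollary} For all $n\ge2$, $D\ge2$ and $0<\delta\le1$, there is a system (\ref{eqSub}) for which at least $\log D/\log(n-1+\delta)-1$ subspaces are needed in Theorem \ref{TheoremS}.
\end{Corollary}

\begin{proof} Let $\rho=n+\delta$, and let $\nu$ be the largest integer with $(\rho-1)^\nu<D$. We may assume that $\nu\ge1$. Take $\alpha$ of degree $D$ as above, with $B\ge\max(\nu,n^{2n/\delta})$. Let $L_1=X_1-\alpha X_2$ and $c_1=1-\rho$, and let $L_i=X_i$ and $c_i=1$ for $i\ge2$. For each $k$, the integer points $(p_k,q_k,x_3,\ldots,x_n)$ with $|x_i|\le q_k$ are solutions. A proper subspace other than the hyperplane $q_kX_1=p_kX_2$ contains at most a fraction $1/(2q_k+1)$ of them. So a covering by at most $B$ proper subspaces uses all $\nu$ of these hyperplanes.
\end{proof}

\begin{Proposition} Suppose that $m$ is even and that $\omega=1/(2\epsilon)$ is an integer. Then Theorem \ref{TheoremRL} becomes false if (\ref{eqRatio}) is replaced by $r_i/r_{i+1}\ge1/(2\epsilon)$.
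\end{Proposition}

\begin{proof} Let $r_i=\omega^{m-i}$, $P=\prod_{i\ {\rm odd}}(x_{i+1}-x_i^\omega)^{r_{i+1}}$ and $\beta_i=b^{\omega^{i-1}}$, where $b$ is a positive integer. Then (\ref{eqHt}) holds for large $b$, but $\ind_\beta P=m/(2\omega)=\epsilon m$.
\end{proof}

\section{The proof of Theorem \ref{TheoremRL}}\label{SecRL}

\subsection{A local multiplicity estimate}
We need the weighted form of a classical inequality. We obtain it by comparing the asymptotic colengths of two graded families of ideals. These are estimated by counting lattice points, in an elementary case of the method of \cite{LM} and \cite{Cu}.

\begin{Lemma}\label{LemmaLoc} Suppose that $A=E[[y_1,\ldots,y_s]]$ is a power series ring over a field, and that $\nu$ is the monomial valuation with $\nu(y_i)=w_i>0$. Let $g_1,\ldots,g_s$ be a system of parameters with $\nu(g_j)\ge a_j>0$. Then
$$
\ell(A/(g_1,\ldots,g_s))\ge\frac{a_1\cdots a_s}{w_1\cdots w_s}.
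$$
\end{Lemma}

\begin{proof} Let $I_n$ be the ideal generated by the products $g^k=g_1^{k_1}\cdots g_s^{k_s}$ with $k\cdot a\ge n$, and let $J_n=\{f\in A\mid\nu(f)\ge n\}$. Then $I_n\subset J_n$. Adjoin to $I_n$ the $g^k$ with $k\cdot a<n$, one at a time, in order of decreasing $k\cdot a$. The resulting chain ends at $A$, and its quotients are cyclic and killed by all the $g_j$. Thus
\begin{align*}
\#\{k\in\NN^s\mid k\cdot w<n\}&=\ell(A/J_n)\le\ell(A/I_n)\\
&\le\ell(A/(g_1,\ldots,g_s))\cdot\#\{k\in\NN^s\mid k\cdot a<n\}.
\end{align*}
Divide by $n^s/s!$ and let $n\to\infty$.
\end{proof}

\subsection{Transcendence bases}
Let $\xi_1,\ldots,\xi_m$ generate a field of transcendence degree $m-s$ over $\Qb$. We call $I\subset\{1,\ldots,m\}$ a {\it cobasis} if the $\xi_i$ with $i\notin I$ form a transcendence basis.

\begin{Lemma}\label{LemmaTr} Suppose that no $\xi_i$ is in $\Qb$. Then there are cobases $I=\{i_1<\cdots<i_s\}$ and $J=\{j_1<\cdots<j_s\}$ with $i_l<j_l$ for all $l$.
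\end{Lemma}

\begin{proof} Let $I$ be the set of $i$ such that $\xi_i$ is algebraic over $\Qb(\xi_{i+1},\ldots,\xi_m)$. Let $J$ be the set of $j$ such that $\xi_j$ is algebraic over $\Qb(\xi_1,\ldots,\xi_{j-1})$. Both are cobases. Write $\td[a,b]$ for the transcendence degree of $\Qb(\xi_a,\ldots,\xi_b)$. For every $j$,
\begin{align*}
\#(J\cap[1,j])&=j-\td[1,j],\\
\#(I\cap[1,j-1])&=j-1-\td[1,m]+\td[j,m].
\end{align*}
Since $\xi_j$ is transcendental, $\td[1,j]+\td[j,m]\ge\td[1,m]+1$. So the second count is at least the first. Taking $j=j_l$ gives $i_l<j_l$.
\end{proof}

\subsection{Heights of cycles}
Let $X=(\PP^1)^m$ over $\Qb$. Let $\cH_i$ be the pullback of $\mathcal O(1)$ from the $i$-th factor, with the canonical metrics given by the maximum norm. Put $\cL=\sum r_i\cH_i$. A polynomial $f$ of degree at most $r_i$ in $x_i$ is a section of $\cL$, and its $v$-adic norm at $z\in\Aff^m$ is $\|f(z)\|_v/\prod_i\max(1,\|z_i\|_v)^{r_i}$. Let $h_{\sup}(f)$ be the sum over $v$ of $n_v$ times the logarithm of the supremum of this norm.

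Let $Y$ be a cycle of dimension $k$ on $X$, and let $\cM_0,\ldots,\cM_k$ be nonnegative integral combinations of the $\cH_i$. We write $(\cM_1\cdots\cM_k\cdot Y)$ for the intersection number and $(\cM_0\cdots\cM_k\mid Y)$ for the normalized height. The height is symmetric and multilinear in the $\cM_i$, and additive in $Y$. We use three standard facts (\cite{Z}, Chapter 1 of \cite{BPS}).
\begin{enumerate}
\item[(H1)] The height is nonnegative if $Y$ is effective, and is zero if $Y=X$.
\item[(H2)] If $Y$ is effective, $k\ge1$, and the section $f$ of $\cL$ vanishes identically on no component of $Y$, then
$$
(\cM_1\cdots\cM_k\mid Y\cdot\dv f)\le(\cL\,\cM_1\cdots\cM_k\mid Y)+h_{\sup}(f)\,(\cM_1\cdots\cM_k\cdot Y).
$$
\item[(H3)] If $x_i$ has the constant value $b\in\Qb$ on the subvariety $Y$, then
$$
(\cH_i\,\cM_1\cdots\cM_k\mid Y)=h(b)\,(\cM_1\cdots\cM_k\cdot Y).
$$
\end{enumerate}
Both (H2) and (H3) come from the recursive formula for the height. In that formula, the logarithm of the norm of a section is integrated at each place against a positive measure of mass $(\cM_1\cdots\cM_k\cdot Y)$. For (H3), one uses the section $1$ of $\cH_i$.

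\subsection{The proof}
Assume the hypotheses of Theorem \ref{TheoremRL}, and suppose that $\theta=\ind_\beta P\ge\epsilon m$. Put
$$
R=r_1+\cdots+r_m,\qquad \eta=h(P)+4R.
$$

{\it Step 1. The choice of a subvariety.} For $t\ge0$, let $V(t)$ be the span of the $\partial_kP$ with $|k|_r\le t$. Its zero set in $\Aff^m$ is
$$
Z(t)=\{z\mid\ind_zP>t\}.
$$
Let $c(t)$ be the least codimension of a component of $Z(t)$ through $\beta$, with $c(t)=m+1$ if $\beta\notin Z(t)$. This is a nondecreasing, right continuous step function. For $1\le j\le m+1$, let
$$
t_j=\min\{t\ge0\mid c(t)\ge j\}.
$$
(Thresholds of this kind are studied for linear series in \cite{AI}.) We have $0=t_1\le\cdots\le t_{m+1}=\theta$.

Let $s+1$ be the largest index $j$ at which $t_j-j\epsilon$ is maximal. Since $\theta\ge\epsilon m$, the value at $j=m+1$ is at least the value at $j=1$. Thus $1\le s\le m$, and
\begin{equation}\label{eqa}
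a_j:=t_{s+1}-t_j\ge(s+1-j)\epsilon\quad\mbox{for }1\le j\le s.
\end{equation}
Choose $t$ with $t_s\le t<t_{s+1}$ so that no number $|k|_r$ lies strictly between $t$ and $t_{s+1}$. Then $c(t)=s$. Let $Z\subset X$ be the closure of a component of $Z(t)$ of codimension $s$ through $\beta$. We have that
\begin{equation}\label{eqVan}
\partial_kP\mbox{ vanishes on $Z$ whenever }|k|_r<t_{s+1}.
\end{equation}

{\it Step 2. Cutting down to $Z$.} Let $Y_0=X$. For $1\le j\le s$, we choose $f_j\in V(t_j)$ which vanishes identically on no component of $Y_{j-1}$. We then let $Y_j$ be the part of the cycle $Y_{j-1}\cdot\dv f_j$ whose components contain $Z$. The choice is possible, since a component of $Y_{j-1}$ contains $\beta$ and has codimension $j-1<c(t_j)$.

The $\cH_i$ are nef, so discarding components does not increase intersection numbers. Hence
\begin{equation}\label{eqBez}
(\cM_1\cdots\cM_{m-j}\cdot Y_j)\le(\cM_1\cdots\cM_{m-j}\,\cL^j\cdot X).
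\end{equation}
For $I\subset\{1,\ldots,m\}$, write $r_I=\prod_{i\in I}r_i$ and $\cH^{(I)}=\prod_{i\notin I}\cH_i$. If $\#I=j$, then
\begin{equation}\label{eqDeg}
(\cH^{(I)}\cL^j\cdot X)=j!\,r_I.
\end{equation}

We may choose the $f_j$ so that
\begin{equation}\label{eqf}
h_{\sup}(f_j)\le\eta.
\end{equation}
To see this, note that each component of $Y_{j-1}$ has positive intersection with some $\cH^{(I)}$, where $\#I=j-1$. Summing (\ref{eqBez}) and (\ref{eqDeg}) over these $I$ shows that there are at most $R^{j-1}$ components. So we can take $f_j=\sum c_k\partial_kP$ with integers $0\le c_k\le R^m$. The sum has at most $2^R$ nonzero terms. Each $\partial_kP$ has at most $2^R$ coefficients, and each of them is a coefficient of $P$ times an integer between $0$ and $2^R$. Therefore
$$
h_{\sup}(f_j)\le h(P)+R\log8+m\log R.
$$
The $r_i$ are distinct by (\ref{eqRatio}), so $m\le\sqrt{2R}$ and $m\log R\le1.05R$. This gives (\ref{eqf}).

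{\it Step 3. The multiplicity.} Every $f_j$ vanishes on $Z$, by (\ref{eqVan}). By construction, $f_1,\ldots,f_s$ is a system of parameters of the regular local ring $\mathcal O_{X,Z}$, and hence a regular sequence. Thus $Y_s=\mu Z$, where
$$
\mu=\ell(\mathcal O_{X,Z}/(f_1,\ldots,f_s)).
$$
Let $E$ be the function field of $Z$, let $\xi_i\in E$ be the image of $x_i$, and let $I$ be any cobasis. The ring $\mathcal O_{X,Z}$ is a localization of the polynomial ring in the $x_i$, $i\in I$, over the field $\Qb(x_i\mid i\notin I)$. Its residue field $E$ is finite and separable over this field. So the substitution
$$
x_i\mapsto\xi_i+y_i\ \ (i\in I),\qquad x_i\mapsto\xi_i\ \ (i\notin I)
$$
identifies its completion with $E[[y_i\mid i\in I]]$. The coefficient of $y^k$ in $f_j$ is $\partial_kf_j(\xi)$. Since $\partial_kf_j\in V(t_j+|k|_r)$, this coefficient is zero for $|k|_r<a_j$, by (\ref{eqVan}). Lemma \ref{LemmaLoc}, with the weights $1/r_i$, and (\ref{eqa}) now give
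\begin{equation}\label{eqLow}
\mu\ge a_1\cdots a_s\,r_I\ge\epsilon^s\,s!\,r_I\quad\mbox{for every cobasis }I.
\end{equation}
The factor $s!$ here will cancel the factorial in (\ref{eqDeg}). This is the reason why no function of $m$ appears in (\ref{eqRatio}).

{\it Step 4. Some coordinate is constant on $Z$.} If $J$ is a cobasis, then $(\cH^{(J)}\cdot Z)\ge1$. So $\mu\le s!\,r_J$, by (\ref{eqBez}) and (\ref{eqDeg}). Comparing with (\ref{eqLow}), we find that $\epsilon^sr_I\le r_J$ for all cobases $I$ and $J$. If no $\xi_i$ were in $\Qb$, then Lemma \ref{LemmaTr} and (\ref{eqRatio}) would provide cobases with $r_I>\epsilon^{-s}r_J$. Hence some $x_i$ is constant on $Z$. Its value is $\beta_i$, since $\beta\in Z$.

{\it Step 5. The height of this coordinate.} Fix a cobasis $I$. It necessarily contains $i$. Put $\cM=\cH_i\cH^{(I)}=\cH^{(I\setminus\{i\})}$. For $1\le j\le s$, it follows from (H1), (H2) and (\ref{eqf}) that
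$$
(\cM\cL^{s-j}\mid Y_j)\le(\cM\cL^{s-j+1}\mid Y_{j-1})+\eta\,(\cM\cL^{s-j}\cdot Y_{j-1}).
$$
The last intersection number is at most $(s-1)!\,r_I/r_i$, by (\ref{eqBez}) and (\ref{eqDeg}). Add these $s$ inequalities. Since $(\cM\cL^s\mid X)=0$, we obtain from (H3) that
$$
\mu\,h(\beta_i)\,(\cH^{(I)}\cdot Z)=(\cM\mid Y_s)\le\eta\,s!\,r_I/r_i.
$$
By (\ref{eqLow}), $r_ih(\beta_i)\le\epsilon^{-s}\eta\le\epsilon^{-m}\eta$. This contradicts (\ref{eqHt}), and Theorem \ref{TheoremRL} is proved.

\section{Proof of Theorem \ref{TheoremK}}\label{SecK}

We use Siegel's lemma in the following form.

\begin{Lemma}\label{LemmaSiegel}(Bombieri and Vaaler \cite{BV}; Section 2.9 of \cite{BG}) Suppose that a set of linear forms in $N$ variables over $\Qb$ is stable under ${\rm Gal}(\Qb/K)$ and has rank $M<N$, and that each form has logarithmic height at most $h$. Then the forms have a common zero $x\in K^N\setminus\{0\}$ with
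$$
h(x)\le\frac M{N-M}\left(h+\frac12\log N\right)+c_K,
$$
where $c_K$ depends only on $K$.
\end{Lemma}

\subsection{The parameters}
For the first bound of Theorem \ref{TheoremK}, let $\kappa=\delta^2/14$. For the second, let $\kappa=(\log\rho)/22$. Put
$$
m=\left\lceil\frac{\log(2d)}\kappa\right\rceil,\qquad\tau=\frac{3\rho-2}{2\rho^2},\qquad\Lambda=\max\left(\frac{8\rho}\delta,\,2(3\rho)^m\right).
$$
Let $V$ be the volume of $\{u\in[0,1]^m\mid\sum u_i\le\tau m\}$. We claim that
\begin{equation}\label{eqVol}
V\le e^{-\kappa m}\le\frac1{2d}.
\end{equation}
For every $\lambda>0$ we have $V^{1/m}\le e^{\lambda\tau}(1-e^{-\lambda})/\lambda$. Taking $\lambda=1/\tau$ gives $V^{1/m}\le e\tau\le3e/(2\rho)$, which proves the claim for $\rho\ge5$. Since $(1-e^{-\lambda})/\lambda\le e^{-\lambda/2+\lambda^2/24}$, taking $\lambda=12(\frac12-\tau)$ gives $V^{1/m}\le e^{-6(1/2-\tau)^2}$. Now
$$
\frac12-\tau=\frac{(\rho-1)(\rho-2)}{2\rho^2}\ge\frac{\min(\delta,1)}9,
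$$
and $6/81$ exceeds both $1/14$ and $(\log5)/22$. This proves the claim for $\rho\le5$.

\subsection{Solutions with rapidly increasing heights}

\begin{Proposition}\label{PropInt} There are no solutions $\beta_1,\ldots,\beta_m$ of (\ref{eqSys}) whose heights $h_i=h(\beta_i)$ satisfy
$$
h_1\ge\Lambda(h_0+5)\quad\mbox{and}\quad h_{i+1}\ge4\rho h_i\ \mbox{ for }1\le i<m.
$$
\end{Proposition}

\begin{proof} Suppose that such solutions exist. They have positive height, so they are in $K$. Let $T$ be a large real number, and put $r_i=\lfloor T/h_i\rfloor$. All terms $o(T)$ refer to $T\to\infty$ with the other data fixed. We have
\begin{equation}\label{eqR}
R:=r_1+\cdots+r_m\le\frac{8T}{7h_1}\le\frac{8T}{7\Lambda(h_0+5)}.
\end{equation}

We identify a polynomial $P$ of degree at most $r_i$ in $x_i$ with its homogenization $F(z_1,\ldots,z_m)$, of degree $r_i$ in the pair of variables $z_i$. Given $\alpha\in\PP^1(\Qb)$, take independent binary linear forms $\ell,\ell'$ such that $\ell$ vanishes at $\alpha$, and write
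\begin{equation}\label{eqExp}
F=\sum_k\gamma_k\prod_{i=1}^m\ell(z_i)^{k_i}\ell'(z_i)^{r_i-k_i}.
\end{equation}
We require, for every $\alpha\in\mathcal A$, that $\gamma_k=0$ whenever $|k|_r<\tau m$. This requirement does not depend on the choice of $\ell$ and $\ell'$. For $\alpha\ne\infty$, it says that $\partial_kP(\alpha,\ldots,\alpha)=0$ for these $k$. For $\alpha=\infty$, it says that certain coefficients of $P$ vanish. So it is given by a Galois stable set of linear equations, each of height at most $(h_0+\log2)R$. By (\ref{eqVol}), the number of equations is at most $\frac12+o(1)$ times the number of unknowns. Lemma \ref{LemmaSiegel} gives a nonzero solution $P$ over $K$ with
\begin{equation}\label{eqhP}
h(P)\le(h_0+\log2)R+o(T).
\end{equation}

Let $\beta=(\beta_1,\ldots,\beta_m)$ and $\theta=\ind_\beta P$. We apply Theorem \ref{TheoremRL} with $\epsilon=1/(3\rho)$. Condition (\ref{eqRatio}) holds for large $T$. So does (\ref{eqHt}), since $r_ih_i=T+o(T)$, while (\ref{eqR}) and (\ref{eqhP}) give
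$$
(3\rho)^m(h(P)+4R)\le\tfrac47T+o(T).
$$
Therefore
\begin{equation}\label{eqUp}
\theta<\frac m{3\rho}.
\end{equation}

We next bound $\theta$ from below. We use the fact that a first nonvanishing derivative is a section twisted by a power of the cotangent bundle. This is familiar from geometric accounts of Roth's method, and it produces the exponents $r_i-2j_i$ below.

Choose $j$ with $|j|_r=\theta$ and $c:=\partial_jP(\beta)\ne0$. Let $b_i=(\beta_i,1)$ and $w_i=(1,0)+\lambda_ib_i$, where the $\lambda_i$ are any scalars. Then
$$
F(b_1+t_1w_1,\ldots,b_m+t_mw_m)=\prod_i(1+\lambda_it_i)^{r_i}\cdot P\left(\Big(\beta_i+\frac{t_i}{1+\lambda_it_i}\Big)_{1\le i\le m}\right).
$$
By the minimality of $|j|_r$, the coefficient of $t_1^{j_1}\cdots t_m^{j_m}$ here is $c$, whatever the $\lambda_i$ are.

Fix a place $v$ of $K$. If $v\notin S$, put $\alpha_v=0$ and $c_v=0$; the inequality in (\ref{eqSys}) then holds trivially. Take $\lambda_i=0$ if $\|\beta_i\|_v\le1$, and $\lambda_i=-1/\beta_i$ otherwise. Then $\|w_i\|_v=\|b_i\|_v^{-1}$. Write $\alpha_v$ as $(a:1)$ or $(1:a)$ with $\|a\|_v\le1$, and use (\ref{eqExp}) with $(\ell,\ell')=(X-aY,Y)$ or $(Y-aX,X)$ respectively. Let $e_v=2$ if $v\mid\infty$, and $e_v=1$ otherwise. We have
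$$
\|\ell(b_i)\|_v=\Delta_v(\alpha_v,\beta_i)\|b_i\|_v\le\|b_i\|_v,\qquad\|\ell'(b_i)\|_v\le\|b_i\|_v,
$$
and $\|\ell(w_i)\|_v$ and $\|\ell'(w_i)\|_v$ are at most $e_v\|b_i\|_v^{-1}$.

The coefficient of $t^{j_i}$ in $\ell(b_i+tw_i)^{k_i}\ell'(b_i+tw_i)^{r_i-k_i}$ is a sum of $\binom{r_i}{j_i}$ products of $r_i$ factors. In each product, $j_i$ factors are values at $w_i$, the others are values at $b_i$, and at least $k_i-j_i$ are equal to $\ell(b_i)$. So this coefficient has absolute value at most
$$
e_v^{2r_i}\,\|b_i\|_v^{r_i-2j_i}\exp\left(-(k_i-j_i)h_ic_v/n_v\right).
$$
We also have $\max_k\|\gamma_k\|_v\le\|P\|_v$ if $v$ is finite, and $\sum_k\|\gamma_k\|_v\le2^Re^{o(T)}\|P\|_v$ if $v$ is infinite. If $v\in S$ and $\gamma_k\ne0$, then
$$
\sum_i(k_i-j_i)h_i\ge(\tau m-\theta)T-o(T).
$$
Finally, $\sum_i(r_i-2j_i)h_i=(m-2\theta)T+o(T)$. The product formula for $c$ thus gives
$$
0\le h(P)+R\log8+(m-2\theta)T-\rho(\tau m-\theta)T+o(T).
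$$
Now $\rho\tau-1=\delta/(2\rho)$, and $h(P)+R\log 8\le\delta T/(7\rho)+o(T)$ by (\ref{eqR}) and (\ref{eqhP}). Dividing by $\delta T$, we get
$$
\theta\ge\frac m{2\rho}-\frac1{7\rho}-o(1).
$$
For large $T$, this contradicts (\ref{eqUp}).
\end{proof}

\subsection{The count}
We recall the usual gap principle. Suppose that $\beta\ne\beta'$ are solutions of (\ref{eqSys}), of heights $h\le h'$. With the conventions of the previous proof,
$$
\Delta_v(\beta,\beta')\le e_v\max(\Delta_v(\alpha_v,\beta),\Delta_v(\alpha_v,\beta'))
$$
for all $v$. This follows from the identity $\det(b,b')\,a=\det(a,b')\,b-\det(a,b)\,b'$ for plane vectors. Since $\sum_vn_v\log\Delta_v(\beta,\beta')=-h-h'$, we get $-h-h'\le\log2-\rho h$. With $\lambda=(\log2)/\delta$, this reads
$$
h'-\lambda\ge(\rho-1)(h-\lambda).
$$
Hence, if $X\ge2\lambda$ and $n$ solutions have heights in $[X,4\rho X)$, then $(\rho-1)^{n-1}<8\rho$. So $n\le5.6/\delta$ if $\delta\le1$, and $n\le5$ if $\rho\ge3$.

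The solutions to be counted have height at least $X_0=\max(h_0,2\lambda)$. We have $h_0+5\le4\rho X_0$. Also $(4\rho)^m\ge2/\delta$, since $m\ge2/\delta$ when $\delta<1$, and so $\Lambda\le(4\rho)^{m+1}$. Thus the range from $X_0$ to $\Lambda(h_0+5)$ is covered by $m+2$ intervals $[X,4\rho X)$ with $X\ge X_0$. By Proposition \ref{PropInt}, another $m-1$ such intervals cover the heights of all the remaining solutions; start each one at the least height not yet covered.

The total is therefore at most
$$
(28\,\delta^{-2}\log(2d)+3)\cdot\frac{5.6}\delta\le182\,\delta^{-3}\log(2d)
$$
in the first case, and at most $5\,(44\log(2d)/\log\rho+3)$ in the second. This proves Theorem \ref{TheoremK}.

\section{Proof of Theorem \ref{TheoremS}}\label{SecS}

The method of this section is Schmidt's (\cite{S1}, \cite{S2}), with refinements from \cite{E2}. The only new ingredient is Theorem \ref{TheoremRL}. We give the whole argument, since the dependence on the degree has to be followed through every step.

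We repeatedly use Liouville's inequality: a nonzero real algebraic number $\gamma$ of degree at most $D_1$ satisfies $\left|\log|\gamma|\right|\le D_1h(\gamma)$.

\subsection{Hyperplanes spanned by small vectors}
Let $N\ge2$, $h_0\ge1$ and $0<\gamma\le1\le A$. Let $M_1,\ldots,M_N$ be independent linear forms in $N$ variables. Suppose that their coefficients lie in a real number field of degree at most $D_1$, and have logarithmic height at most $h_0$. Let $e_1,\ldots,e_N\in[-A,A]$ satisfy $\sum e_l\le-\gamma$. For $Q>1$, put
$$
\Pi(Q)=\{y\in\ZZ^N\mid|M_l(y)|\le Q^{e_l}\mbox{ for all }l\},
$$
and let $V(Q)\subset\QQ^N$ be the span of $\Pi(Q)$.

\begin{Proposition}\label{PropHyp} There is a constant $C=C(N,A,\gamma)$ such that the spaces $V(Q)$ with $\log Q\ge CD_1h_0$ are all proper, and at most $C\log(2D_1)$ different hyperplanes occur among them.
\end{Proposition}

\begin{proof} In this proof, constants depend only on $N$, $A$ and $\gamma$. Put $G=D_1h_0$. We consider only those $Q$ with $\log Q\ge C_0G$, for a sufficiently large constant $C_0$.

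{\it Step 1. A gap principle.} Let $y_1,\ldots,y_N$ lie in the union of the $\Pi(Q')$ with $Q\le Q'\le Q^{1+\gamma/(2NA)}$. Then
$$
|\det(y_1,\ldots,y_N)|\le e^{O(G)}Q^{-\gamma/2}<1.
$$
So this union lies in one proper subspace. In particular $V(Q)$ is proper, and the $Q$ with $\log Q$ in a range $[X,\Omega X]$ give $O(1+\log\Omega)$ hyperplanes.

{\it Step 2. The height of a hyperplane.} Define linear forms $M_l^*$ by $u\cdot y=\sum_lM_l^*(u)M_l(y)$. Their coefficients have height $O(h_0)$. Let
$$
W=\{u\in\QQ^N\mid M_l^*(u)=0\mbox{ for all $l$ with }e_l>-\gamma/2\}.
$$
Suppose that $W\ne0$. By Lemma \ref{LemmaSiegel}, applied to the conjugates of these $M_l^*$, it contains an integer vector $u\ne0$ with $\log\|u\|=O(h_0)$. For $y\in\Pi(Q)$ we have $|u\cdot y|\le e^{O(G)}Q^{-\gamma/2}<1$, so $u\cdot y=0$. Then at most one hyperplane occurs. We may therefore assume that $W=0$.

Suppose that $V(Q)$ is a hyperplane, with primitive integer normal vector $u$. Choose a basis $y_1,\ldots,y_{N-1}\in\Pi(Q)$ of $V(Q)$. The linear form $\det(y_1,\ldots,y_{N-1},y)$ is a nonzero integer multiple of $u\cdot y$. Expanding the determinant in the coordinates $M_l$ gives $|M_l^*(u)|\le e^{O(G)}Q^{-\gamma-e_l}$ for all $l$. As $u\notin W$, there is an $l$ with
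$$
0<|M_l^*(u)|\le e^{O(G)}Q^{-\gamma/2}.
$$
By Liouville's inequality, $\log|M_l^*(u)|\ge-D_1h(u)-O(G)$. Hence
\begin{equation}\label{eqhu}
h(u)\ge\frac\gamma{4D_1}\log Q.
\end{equation}

{\it Step 3. The auxiliary polynomial.} Put $\epsilon=\gamma/(6N^2A)$ and $m=\lceil\epsilon^{-2}\log(4ND_1)\rceil$. Let $C_1\ge C_0$ be a sufficiently large constant. We will show that there are no $Q_1,\ldots,Q_m$ such that all the $V_i=V(Q_i)$ are hyperplanes and
\begin{equation}\label{eqQ}
\log Q_1\ge C_1\epsilon^{-m}G,\qquad\log Q_{i+1}\ge\frac2\epsilon\log Q_i.
\end{equation}
Granting this, the values of $\log Q$ for which $V(Q)$ is a hyperplane lie in $[C_0G,C_1\epsilon^{-m}G]$ and in at most $m-1$ ranges $[X,4X/\epsilon]$. By Step 1, there are then $O(m)=O(\log2D_1)$ hyperplanes, as required.

Suppose that $Q_1,\ldots,Q_m$ exist. Let $T\to\infty$ and $r_i=\lfloor T/\log Q_i\rfloor$, so that $R=\sum r_i\le2T/\log Q_1$. Consider the polynomials in $m$ blocks $X_1,\ldots,X_m$ of $N$ variables which are homogeneous of degree $r_i$ in $X_i$. They have a basis consisting of the products $M^k=\prod_{i,l}M_l(X_i)^{k_{il}}$ with $\sum_lk_{il}=r_i$. Put $\sigma_l(k)=\sum_ik_{il}/r_i$, and call $k$ {\it balanced} if $|\sigma_l(k)-m/N|\le\epsilon m$ for all $l$.

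For uniformly random $k$, the number $\sigma_l(k)$ is a sum of $m$ independent variables in $[0,1]$, each of mean $1/N$. By Hoeffding's inequality, the proportion of unbalanced $k$ is at most $2Ne^{-2\epsilon^2m}\le1/(2D_1)$. The coefficient of $M^k$ in a polynomial is a linear form in its ordinary coefficients. This form has height $O(h_0R)$ and at most $D_1$ conjugates. So Lemma \ref{LemmaSiegel} gives a polynomial $P\ne0$ with coprime integer coefficients, involving only balanced $M^k$, such that
$$
h(P)=O(h_0R)+o(T).
$$

{\it Step 4. The index along $V_1\times\cdots\times V_m$.} Let $u_i$ be the primitive normal vector of $V_i$. Renumber the variables in each block so that $u_{i1}\ne0$ and $\beta_i=-u_{i2}/u_{i1}$ has $h(\beta_i)\ge h(u_i)/N$. Let $\mathfrak a$ be the ideal generated by the products $\prod_i(u_i\cdot X_i)^{j_i}$ with $|j|_r\ge\epsilon m$. We claim that $P\notin\mathfrak a$.

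Suppose that $P\in\mathfrak a$. The forms $u_i\cdot X_i$ and the $X_{il}$ with $l\ge2$ are a system of coordinates, so each such $X_{il}$ is a nonzerodivisor modulo $\mathfrak a$. For each $X_{il}$ with $l\ge3$ in turn, divide the polynomial by the highest possible power of $X_{il}$, and then set $X_{il}=0$, both in the polynomial and in $\mathfrak a$. Finally set all $X_{i2}=1$. We obtain a nonzero polynomial $P_0$ in $X_{11},\ldots,X_{m1}$, of degree at most $r_i$ in $X_{i1}$, with $h(P_0)\le h(P)$ and $\ind_\beta P_0\ge\epsilon m$. But by (\ref{eqhu}) and (\ref{eqQ}),
$$
r_ih(\beta_i)\ge\frac{\gamma T}{4ND_1}-o(T),\qquad\epsilon^{-m}(h(P_0)+4R)\le O\left(\frac T{C_1D_1}\right)+o(T),
$$
and (\ref{eqRatio}) holds for large $T$. For large $C_1$ this contradicts Theorem \ref{TheoremRL}, which proves the claim.

Hence some derivative $P'=\prod_i(\partial/\partial X_{i1})^{j_i}P$ with $|j|_r<\epsilon m$ does not vanish identically on $V_1\times\cdots\times V_m$.

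{\it Step 5. The contradiction.} Choose a basis $y_{i1},\ldots,y_{i,N-1}\in\Pi(Q_i)$ of $V_i$, and substitute $X_i=\sum_la_{il}y_{il}$ in $P'$. The result is a nonzero polynomial of degree at most $r_i$ in each $a_{il}$. A nonzero polynomial of degree at most $r_i$ in one variable vanishes to order less than $\epsilon r_i/N$ at some integer in $[0,N/\epsilon]$. Apply this to the $a_{il}$ one after another, and then use the chain rule. We find points $y_i\in\ZZ^N$ with
$$
|M_l(y_i)|\le(N^2/\epsilon)\,Q_i^{e_l},
$$
and a divided partial derivative $P''$ of $P$, of order $s_i$ in the block $X_i$, such that $\sum s_i/r_i\le2\epsilon m$ and $P''(y_1,\ldots,y_m)$ is a nonzero integer.

The polynomial $P''$ is a linear combination of products $M^{k'}$ with $|\sigma_l(k')-m/N|\le3\epsilon m$ for all $l$. The coefficients in this combination have absolute value at most $\exp(O(GR)+o(T))$. For these $k'$,
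$$
\sum_le_l\sigma_l(k')\le-\frac{\gamma m}N+3NA\epsilon m=-\frac{\gamma m}{2N}.
$$
Since $GR\le2T/C_1$, we get
$$
0\le\log|P''(y_1,\ldots,y_m)|\le\left(O(1/C_1)-\frac{\gamma m}{2N}\right)T+o(T).
$$
This is impossible for large $C_1$ and $T$.
\end{proof}

\subsection{Reduction to hyperplanes}
The next lemma is Evertse's form of a lemma of Davenport (\cite{E2}; Section 7.5 of \cite{BG}).

\begin{Lemma}\label{LemmaDav} Suppose that $g_1,\ldots,g_n$ is a basis of a real vector space, that $\ell_1,\ldots,\ell_n$ are independent linear forms on it, and that $|\ell_i(g_j)|\le\lambda_j$ for all $i,j$, where $\lambda_1\le\cdots\le\lambda_n$. Then, after permuting the $\ell_i$, there are vectors $g_j'\in g_j+\ZZ g_1+\cdots+\ZZ g_{j-1}$ with
$$
|\ell_i(g_j')|=O_n(\min(\lambda_i,\lambda_j))\quad\mbox{for all }i,j.
$$
\end{Lemma}

\begin{proof} We use induction on $n$. Permute the forms so that $\ell_n=\sum_{i<n}b_i\ell_i$ on the span of $g_1,\ldots,g_{n-1}$, with $|b_i|\le1$. The forms $\ell_1,\ldots,\ell_{n-1}$ are independent on this span. Induction gives $g_1',\ldots,g_{n-1}'$, and then $\ell_n(g_j')=O(\lambda_j)$ for $j<n$. Choose real numbers $\xi_j$ with $\ell_i(g_n)=\sum_{j<n}\xi_j\ell_i(g_j')$ for $i<n$, and let $g_n'=g_n-\sum_{j<n}\lfloor\xi_j\rfloor g_j'$. Then $\ell_i(g_n')=O(\lambda_i)$ for $i<n$. The form $\ell_n-\sum b_i\ell_i$ has the same value at $g_n'$ as at $g_n$, so $\ell_n(g_n')=O(\lambda_n)$.
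\end{proof}

We can now prove Theorem \ref{TheoremS}. Constants depend only on $n$ and $\delta$. By increasing the $c_i$, we may assume that $\sum c_i=-\delta$ and $-n\le c_i\le1$. The coefficients of the $L_i$ generate a field of degree at most $D_1=D^{n^2}$. Put $G=D_1\log(2H)$ and $\Theta=|\det(L_1,\ldots,L_n)|$. Let $C_2$ be a sufficiently large constant.

If $Q\ge n^{2n/\delta}$, then any $n$ solutions of (\ref{eqSub}) with $Q\le\|x\|\le Q^{1+\delta/(2n)}$ have a determinant of absolute value at most $n!\,Q^{-\delta/2}<1$. So the solutions in this range lie in one proper subspace. It follows that the solutions with
$$
\max(H,n^{2n/\delta})\le\|x\|\le e^{C_2G}
$$
lie in $O(\log2D)$ proper subspaces.

Now let $x$ be a solution with $Q:=\|x\|>e^{C_2G}$. The forms
$$
\ell_i=\Theta^{-1/n}Q^{-c_i-\delta/n}L_i
$$
have determinant $\pm1$. Let $\lambda_1\le\cdots\le\lambda_n$ be the successive minima of the norm $\max_i|\ell_i|$ on $\ZZ^n$, attained at independent vectors $g_1,\ldots,g_n$. By Minkowski's theorem, $1/n!\le\lambda_1\cdots\lambda_n\le1$, so $\lambda_n\ge1/n$. The standard basis vectors show that $\lambda_n\le Q^{O(1)}$. Hence $|\log\lambda_i|=O(\log Q)$ for all $i$.

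The norm of $x$ is at most $Q^{-\delta/n}<1/n$. Let $k_0$ be the number of minima which are at most $Q^{-\delta/n}$, so that $1\le k_0<n$. There is a $k$ with $k_0\le k<n$ and
$$
\lambda_k/\lambda_{k+1}=O(Q^{-\delta/n^2}).
$$
The vector $x$ lies in the span $U$ of $g_1,\ldots,g_k$, since its norm is less than $\lambda_{k+1}$. It remains to count the spaces $U$.

Apply Lemma \ref{LemmaDav}, permuting the $L_i$ and $c_i$ along with the $\ell_i$. Let $N=\binom nk$. For subsets $I,J$ of $\{1,\ldots,n\}$ with $n-k$ elements, put
$$
L_I=\bigwedge_{i\in I}L_i,\qquad g_J=\bigwedge_{j\in J}g_j'\in\ZZ^N,\qquad\lambda_I=\prod_{i\in I}\lambda_i.
$$
The $L_I$ are $N$ independent linear forms whose coefficients have logarithmic height $O(\log2H)$. Expanding the determinant $L_I(g_J)$ gives
$$
|L_I(g_J)|\le e^{O(G)}Q^{\sum_{i\in I}(c_i+\delta/n)}\min(\lambda_I,\lambda_J).
$$
Let $I_0=\{k+1,\ldots,n\}$, and suppose that $J\ne I_0$. We bound the minimum by $\lambda_I$ if $I\ne I_0$, and by $\lambda_{I_0}\lambda_k/\lambda_{k+1}$ if $I=I_0$. The resulting bounds do not depend on $J$, and their product over all $I$ is at most $e^{O(G)}Q^{-\delta/n^2}$. So for large $C_2$ there are exponents $e_I=O(1)$ with $\sum_Ie_I\le-\delta/(2n^2)$ and
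$$
|L_I(g_J)|\le Q^{e_I}\quad\mbox{for all $I$ and all }J\ne I_0.
$$
Round each $e_I$ up to a multiple of $\delta/(4n^2N)$. Then $\sum e_I\le-\delta/(4n^2)$, and there are only $O(1)$ possibilities for $k$, the permutation and the vector $(e_I)$.

Fix one of these possibilities, and apply Proposition \ref{PropHyp} to the forms $L_I$, with $h_0=O(\log 2H)$. The space $V(Q)$ is proper and contains the $N-1$ independent vectors $g_J$ with $J\ne I_0$. So it is the hyperplane
$$
\Big\{y\in{\textstyle\bigwedge^{n-k}}\QQ^n\ \Big|\ g_1'\wedge\cdots\wedge g_k'\wedge y=0\Big\},
$$
and this hyperplane determines $U$. Thus there are $O(\log2D_1)=O(\log2D)$ possibilities for $U$. This proves Theorem \ref{TheoremS}.

\end{document}
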